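# Rational dilation fails in every dimension above two, and a converse to Andô's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that rational dilation fails on every compact subset of $\mathbb C^d$, $d\ge3$, with nonempty interior. There is always a counterexample consisting of $6\times6$ matrices. In $\mathbb C^2$, rational dilation holds on a convex body if and only if the body is linearly equivalent to a product of two planar sets, and it fails on every bounded domain with $C^2$ boundary. This solves the rational dilation problem for all bounded domains of dimension at least three and for all bounded convex domains. In particular, the disc and the bidisc are the only norm balls on which rational dilation holds.

## 1. Introduction

Let $K\subset\mathbb C^d$ be compact, and let $\operatorname{Rat}(K)$ be the algebra of rational functions with poles off $K$, with the supremum norm $\|\cdot\|_K$. The set $K$ is a *spectral set* for a commuting tuple $T$ on a Hilbert space $\mathcal H$ if it contains the joint spectrum of $T$ and $\|f(T)\|\le\|f\|_K$ for all $f\in\operatorname{Rat}(K)$.

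A *normal $K$-dilation* of $T$ is a commuting normal tuple $N$ on a larger Hilbert space, with joint spectrum in $K$, such that
$$f(T)=P_{\mathcal H}f(N)|_{\mathcal H}\qquad(f\in \operatorname{Rat}(K)).$$
*Rational dilation holds on $K$* if every tuple with spectral set $K$ has such a dilation with spectrum in the Shilov boundary. For a bounded domain, these notions refer to its closure. Put
$$\operatorname{cb}_K(T)=\sup\{\|G(T)\|: G\text{ a matrix over }\operatorname{Rat}(K),\ \|G\|_K\le1\}.$$
Any normal $K$-dilation forces $\operatorname{cb}_K(T)=1$. Conversely, Arveson [4] showed that $\operatorname{cb}_K(T)=1$ yields a dilation on the Shilov boundary. The rational dilation problem asks for which $K$ rational dilation holds.

### Previous results

Rational dilation holds on the disc (Sz.-Nagy), the annulus [1], the bidisc [3] and the symmetrized bidisc [2]. It is known to fail on:

* triply connected planar domains (Agler–Harland–Raphael; Dritschel–McCullough [8]);
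* the tridisc (Parrott [19]) and all **norm balls** in $\mathbb C^d$, $d\ge3$ (Paulsen [20], Pisier [21, Ch. 3]);
* **strongly pseudoconvex** domains in dimension at least two (Meyer [14]);
* various families of norm balls in $\mathbb C^2$ (see [15], [10]);
* the tetrablock (Mandal–Ray [13], 2026), the pentablock and hexablock (Pal–Tomar [18], 2026), and related domains from $\mu$-synthesis [9].

A counterexample on the symmetrized tridisc was proposed in [17], by a method parallel to a tetrablock argument in which Ball and Sau [5] found a gap.

The results for norm balls and for the tetrablock rest on identifying a cotangent operator space as a minimal operator space. No such identification is available for a general domain. In dimension two, this approach does not settle even the norm balls. Ray [22] recently found uncountably many two-dimensional spaces with a unique operator space structure, and for their balls the obstruction at the origin vanishes.

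### New results

**Theorem A.** *Let $d\ge3$, let $K\subset\mathbb C^d$ be compact, and let $w$ be any interior point of $K$. There is a commuting tuple $T$ of $6\times6$ matrices, with joint spectrum $\{w\}$ and spectral set $K$, such that*
$$\operatorname{cb}_K(T)\ge 2/\sqrt3 .$$
*Hence rational dilation fails on $K$. With larger matrices one can achieve $\operatorname{cb}_K(T)\ge\frac12\sqrt{d+2}$.*

No convexity, symmetry or boundary regularity is assumed. Theorem A covers all the domains of dimension at least three listed above, and all symmetrized polydiscs of dimension at least three.

A *convex body* is a compact convex set with nonempty interior.

**Theorem B.** *For a convex body $K\subset\mathbb C^2$ the following are equivalent.*

1. *Rational dilation holds on $K$.*
2. *Every commuting pair of $3\times3$ matrices with spectral set $K$ has a normal $K$-dilation.*
3. *An invertible complex-linear map takes $K$ onto a product of two planar convex bodies.*

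**Theorem C.** *Rational dilation fails, already for $3\times3$ matrices, on every bounded domain in $\mathbb C^2$ with $C^2$ boundary.*

**Corollary.** *Rational dilation holds on a convex body in $\mathbb C^d$ if and only if $d=1$, or $d=2$ and the body is linearly equivalent to a product. It holds on the unit ball of a norm on $\mathbb C^d$ if and only if that ball is linearly equivalent to the disc or the bidisc.*

We do not classify the sets in $\mathbb C^2$ that are neither convex nor smooth. The symmetrized bidisc is one of them.

### Method

Parts of our argument resemble Pal's passage from an abstract dilation to an explicit one on the symmetrized bidisc [16], which builds on [6]. It has two steps. First, the corner of a triangular block contraction is factored through defect operators, which produces a *fundamental operator* of numerical radius at most one. Second, the dilation is realized on the minimal unitary dilation space of a single contraction, where fundamental operators appear as Toeplitz coefficients.

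Here similar steps give obstructions. The corner factorization supplies test tuples of Parrott's type. For Theorem B we compress a hypothetical dilation to the minimal unitary dilation space of one extremal contraction. The Toeplitz symbols give analytic discs in $K$, and their derivatives are given by the numerical ranges of $2\times2$ fundamental operators. The resulting discs force $K$ to be a product.

The use of Euclidean approximation and exterior powers in Theorem A is modelled on the comparison of minimal and maximal operator space structures [20, 21]. The new point is to assemble the matrix function from scalar extremal functions at John contact points. The cotangent operator space then never has to be computed.

## 2. Two lemmas

Write $\mathbb D$ for the open unit disc, $\mathbb T$ for its boundary, and $X$ for the space of linear forms on $\mathbb C^d$. For $w\in\operatorname{int}K$ and $x\in X$ put
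$$\|x\|_w=\inf\{\|f\|_K: f\in\operatorname{Rat}(K),\ f(w)=0,\ Df(w)=x\}.$$
This is a norm, by the Cauchy estimates. Denote its dual norm on $\mathbb C^d$ by $\gamma_K(w;\cdot)$. The Schwarz lemma gives
$$|x(\varphi'(0))|\le\|x\|_w\quad\text{for holomorphic }\varphi:\mathbb D\to K\text{ with }\varphi(0)=w.\tag{2.1}$$

The first lemma is standard; see [19, 20].

**Lemma 1.** *Let $u:X\to B(\mathcal H_0,\mathcal H_1)$ be linear, with $\|u(x)\|\le\|x\|_w$. Then*
$$f\longmapsto\begin{pmatrix}f(w)I&u(Df(w))\\0&f(w)I\end{pmatrix}\quad\text{on }\mathcal H_1\oplus\mathcal H_0$$
*is the functional calculus of a commuting tuple $T$ with joint spectrum $\{w\}$ and spectral set $K$.*

*Proof.* The map is a unital homomorphism by the Leibniz rule. Let $T$ be the image of the coordinate functions. Suppose $\|f\|_K<1$ and put $a=f(w)$. The function $(f-a)/(1-\bar af)$ shows that $\|Df(w)\|_w\le1-|a|^2$. Hence the corner has the form $(1-|a|^2)^{1/2}C(1-|a|^2)^{1/2}$ with $\|C\|\le1$. This is the Douglas–Muhly–Pearcy criterion [7] for the block matrix to be a contraction. ∎

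The case $y=0$ of the next lemma is John's theorem [12]. In an inner product space, $xx^*$ denotes the operator $\langle\cdot,x\rangle x$.

**Lemma 2.** *Let $(Y,\|\cdot\|)$ be a finite-dimensional complex normed space and let $y\in Y$. There are an inner product with norm $\|\cdot\|_2\le\|\cdot\|$, finitely many vectors $y_j$ with $\|y_j\|_2=\|y_j\|=1$, and numbers $c_j>0$ such that*
$$\sum_jc_j\,y_jy_j^*=I+yy^*.$$

*Proof.* Fix a basis. Maximize $e^{Q(y,y)}\det Q$ over the compact set of positive semidefinite Hermitian forms with $Q(x,x)\le\|x\|^2$ for all $x$. A maximizer is positive definite, and we take it as the inner product.

Let $Z=\{x:\|x\|_2=\|x\|=1\}$. The convex cone generated by $\{xx^*:x\in Z\}$ is closed, because its generators form a compact set of operators of trace one. Suppose that $B=I+yy^*$ is not in this cone. By separation there is a Hermitian $H$ with $\operatorname{tr}(HB)>0$ and $\langle Hx,x\rangle\le0$ on $Z$. Subtracting a small multiple of $I$, we may assume $\langle Hx,x\rangle<0$ on $Z$.

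On the compact set $\{\|x\|=1,\ \langle Hx,x\rangle\ge0\}$, the norm $\|x\|_2$ is bounded away from $1$. So the form $\langle(I+tH)\cdot,\cdot\rangle$ is admissible for small $t>0$. Along these forms, the logarithm of the maximized quantity has derivative
$$\operatorname{tr}H+\langle Hy,y\rangle=\operatorname{tr}(HB)>0$$
at $t=0$. This is a contradiction. ∎

## 3. Proof of Theorem A

**Proposition 3.** *Let $\pi:X\to Y$ be a linear surjection onto an $n$-dimensional space, and give $Y$ the quotient norm $\|\cdot\|_Y$ of $\|\cdot\|_w$. Suppose that $Y$ has an inner product with $\|\cdot\|_2\le\|\cdot\|_Y$, and that finitely many $c_j>0$ and $y_j\in Y$ satisfy*
$$\sum_jc_jy_jy_j^*=I,\qquad \|y_j\|_2=1,\qquad\|y_j\|_Y\le M.$$
*Put $\beta=\max_{\|v\|_2=1}\sum_jc_j|\langle y_j,v\rangle|$. For each $1\le k\le n$ there is a commuting tuple $T$ on $\Lambda^kY\oplus\Lambda^{k-1}Y$, with joint spectrum $\{w\}$ and spectral set $K$, such that*
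$$\operatorname{cb}_K(T)\ge\frac{\sqrt{k(n-k+1)}}{M\beta}.$$
*Moreover $\beta\le\sqrt n$. Equality requires a unit vector $v$ for which all the numbers $|\langle y_j,v\rangle|$ are equal.*

*Proof.* Taking traces gives $\sum c_j=n$. Also $\sum c_j|\langle y_j,v\rangle|^2=1$ for unit vectors $v$. The assertions about $\beta$ follow from the Cauchy–Schwarz inequality.

Fix an orthonormal basis $b_1,\dots,b_n$ of $Y$, and use the induced orthonormal bases of the exterior powers. Let
$$a(y):\Lambda^{k-1}Y\to\Lambda^kY,\qquad a(y)\xi=y\wedge\xi.$$
Then $\|a(y)\|=\|y\|_2$, so Lemma 1 applies to $u=a\circ\pi$. Let $T$ be the resulting tuple.

Given $\varepsilon>0$, choose $f_j\in\operatorname{Rat}(K)$ with $f_j(w)=0$, $\pi(Df_j(w))=y_j$ and $\|f_j\|_K\le M+\varepsilon$. With bars denoting entrywise conjugation, set
$$G(z)=\sum_jc_jf_j(z)\,\overline{a(y_j)}.$$
For $z\in K$,
$$\|G(z)\|=\Big\|\sum_jc_j\overline{f_j(z)}\,y_j\Big\|_2\le(M+\varepsilon)\beta.$$

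The only nonzero block of $G(T)$ is $\sum_jc_j\overline{a(y_j)}\otimes a(y_j)$. On matrices with the Hilbert–Schmidt norm, this is the map $A\mapsto\sum_jc_ja(y_j)Aa(y_j)^*$. It sends the identity of $\Lambda^{k-1}Y$ to
$$\sum_jc_ja(y_j)a(y_j)^*=\sum_{i=1}^na(b_i)a(b_i)^*=kI_{\Lambda^kY}.$$
The first equality uses $\sum c_jy_jy_j^*=I$. The second holds because $a(b_i)a(b_i)^*$ projects onto the span of the basic wedges containing $b_i$. Therefore
$$\|G(T)\|\ge k\binom nk^{1/2}\binom n{k-1}^{-1/2}=\sqrt{k(n-k+1)}.$$
Let $\varepsilon\to0$. ∎

*Proof of Theorem A.* By Lemma 2 with $y=0$, every quotient $Y$ satisfies the hypotheses of Proposition 3 with $M=1$. Take $n=3$ and $k=2$. Then $\Lambda^2Y\oplus\Lambda^1Y$ has dimension $6$, and $\operatorname{cb}_K(T)\ge2/\sqrt3$.

For the last assertion take $n=d$ and $k=\lceil d/2\rceil$, so that $k(d-k+1)\ge d(d+2)/4$. ∎

**Remark.** The same proof applies to any uniform algebra with three linearly independent continuous point derivations at one character $\chi$. Together they map $\ker\chi$ onto $Y=\mathbb C^3$, which receives the quotient norm. Every such algebra therefore has a unital contractive representation on $\mathbb C^6$ that is not completely contractive.

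## 4. Proof of Theorem B

Throughout this section $K\subset\mathbb C^2$ is a convex body and $\Omega=\operatorname{int}K$. We use three standard facts.

**(F1)** Polynomials are dense in $\operatorname{Rat}(K)$. If $f:\Omega\to\mathbb D$ is holomorphic and $f(w)=0$, then $\|Df(w)\|_w\le1$. Both statements follow from the Oka–Weil theorem. For the second, apply it to $f(w+r(z-w))$ and let $r\uparrow1$.

**(F2)** A holomorphic map from a planar domain into $K$ that meets $\partial K$ takes all its values in $\partial K$, and in one complex line. Indeed, a supporting linear form is constant along the map, by the maximum principle.

**(F3)** *Lempert's theorem* (see [11, Ch. 11]). Let $q\in\Omega$, and let a point $q'\in\Omega$, or a vector $v\neq0$, be given. There are holomorphic maps $\varphi:\mathbb D\to\Omega$ and $f:\Omega\to\mathbb D$ with $f\circ\varphi=\mathrm{id}$ and $\varphi(0)=q$, such that $q'\in\varphi(\mathbb D)$, or respectively $\varphi'(0)$ is a positive multiple of $v$. By (F1) and (2.1), $\gamma_K(q;\varphi'(0))=1$.

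The implication (1)⇒(2) is trivial.

For (3)⇒(1), let $K=K_1\times K_2$. The Riemann maps extend to homeomorphisms $K_j\to\overline{\mathbb D}$, and these maps and their inverses are uniform limits of polynomials. Composition with them identifies the bidisc algebra completely isometrically with the closure of $\operatorname{Rat}(K)$. By Andô's theorem [3], unital contractive representations of the bidisc algebra are completely contractive. Arveson's theorem now gives (1). The same argument, with Sz.-Nagy's theorem, gives the case $d=1$ of the Corollary.

We prove (2)⇒(3) in four steps.

### Step 1. Fundamental operators and analytic discs

**Lemma 4.** *Assume (2), and let $w\in\Omega$. Suppose that $X$ has an inner product with $\|\cdot\|_2\le\|\cdot\|_w$, and a basis $x_1,x_2$ with $\|x_j\|_2=\|x_j\|_w=1$. Then there are distinct holomorphic maps $\varphi,\psi:\mathbb D\to K$ with*
$$\varphi(0)=\psi(0)=w,\qquad x_1(\varphi'(0))=x_1(\psi'(0))=1.$$

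*Proof.* Translate so that $w=0$. Apply Lemma 1 with $\mathcal H_0=\mathbb C$, $\mathcal H_1=E:=(X,\|\cdot\|_2)$ and $u(x)1=x$. This gives a pair $T$ on the three-dimensional space $\mathcal H=E\oplus\mathbb C$. The vector $\xi=0\oplus1$ satisfies $f(T)\xi=Df(0)\oplus f(0)$. Let $N$ be a normal $K$-dilation of $T$.

Choose $f_{j,n}\in\operatorname{Rat}(K)$ with $f_{j,n}(0)=0$, $Df_{j,n}(0)=x_j$ and $\|f_{j,n}\|_K\le1+1/n$. The vector $f_{j,n}(N)\xi$ has norm at most $1+1/n$, and its projection onto $\mathcal H$ is the unit vector $x_j$. Hence $f_{j,n}(N)\xi\to x_j$.

So $\mathcal H$ lies in the reducing subspace for $N$ generated by $\xi$. Identify that subspace with $L^2(\mu)$, where $\mu$ is a probability measure on $K$, $\xi=1$, and $N$ is multiplication by the coordinates. Write $\hat x\in L^2(\mu)$ for the function corresponding to the vector $x\in E$, and put $e_j=\hat x_j$. Then
$$P_Ef=\widehat{Df(0)}\qquad(f\in\operatorname{Rat}(K)).\tag{4.1}$$
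After passing to a subsequence, $f_{j,n}\to e_j$ boundedly and almost everywhere. Thus $|e_j|\le1$. Since $e_j$ is a unit vector,
$$|e_1|=|e_2|=1\quad\mu\text{-a.e.}\tag{4.2}$$

By (4.1), a product of two or more functions in $\operatorname{Rat}(K)$ vanishing at $0$ is orthogonal to $E$. Taking bounded limits and linear combinations, we obtain, for all $e\in E$ and $x\in X$,
$$\int e_1^n|e|^2d\mu=0\quad(n\ge1),\qquad\int x(z)\,e_1^n|e|^2d\mu=0\quad(n\ge0).\tag{4.3}$$

Define the *fundamental operators*
$$F(x):E\to E,\qquad F(x)e=P_E\big(\bar e_1\,x(z)\,e\big).$$
To explain the name, note that $E$ is the defect space of the contraction $P=\lim_n f_{1,n}(T)$. Multiplication by $e_1$ on $\bigoplus_{n\in\mathbb Z}e_1^nE$ is the minimal unitary dilation of $P$. The compression of $x(N)$ to that space is block Toeplitz, and $F(x)$ is its first coefficient.

For a unit vector $e\in E$ put
$$\varphi_e(\lambda)=\int_K z\,\frac{1-|\lambda|^2}{|e_1(z)-\lambda|^2}\,|e(z)|^2\,d\mu(z),\qquad\lambda\in\mathbb D.$$
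The Poisson kernel here equals $\sum_{n\ge1}\lambda^n\bar e_1^{\,n}+\sum_{n\ge0}\bar\lambda^ne_1^n$. By the first identity in (4.3), $\varphi_e(\lambda)$ is the barycentre of a probability measure on $K$. It therefore lies in $K$. By the second identity,
$$\varphi_e(\lambda)=\sum_{n\ge1}\lambda^n\int z\,\bar e_1^{\,n}|e|^2d\mu.$$
Thus $\varphi_e$ is holomorphic, $\varphi_e(0)=0$, and
$$x(\varphi_e'(0))=\langle F(x)e,e\rangle.\tag{4.4}$$
By (2.1), the numerical radius of $F(x)$ is at most $\|x\|_0$. By (4.1) and (4.2), $F(x)e_1=\hat x$.

We claim that $F(x_1)=I$. We have $F(x_1)e_1=e_1$, and $I-\operatorname{Re}F(x_1)$ is positive. This positive operator must therefore annihilate $e_1$, which gives $F(x_1)^*e_1=e_1$. Hence $F(x_1)=1\oplus\alpha$ on $\mathbb Ce_1\oplus(E\ominus\mathbb Ce_1)$, for some scalar $\alpha$. By (4.2),
$$\langle F(x_1)e_2,e_2\rangle=\int\bar e_1x_1(z)\,d\mu=\langle F(x_1)e_1,e_1\rangle=1.$$
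Since the unit vector $e_2$ is not a multiple of $e_1$, this forces $\alpha=1$.

On the other hand $F(x_2)e_1=e_2$, so $F(x_2)$ is not scalar. There are therefore unit vectors $e,e'$ with $\langle F(x_2)e,e\rangle\ne\langle F(x_2)e',e'\rangle$. By (4.4), the maps $\varphi_e$ and $\varphi_{e'}$ have the required properties. ∎

### Step 2. Two extremal discs force a conformal projection

The dual function $h$ in the next proof is the one used by Lempert and by Royden and Wong (see [11]). We include its construction because $\partial K$ need not be smooth.

**Lemma 5.** *Let $\|x\|_w=1$. Suppose that $\varphi\ne\psi$ are holomorphic maps $\mathbb D\to K$ with $\varphi(0)=\psi(0)=w\in\Omega$ and $x(\varphi'(0))=x(\psi'(0))=1$. Then $x\circ\varphi$ maps $\mathbb D$ conformally onto $x(\Omega)$.*

*Proof.* Take $w=0$, and let $p$ be the Minkowski functional of $K$. Let $A_0\subset C(\mathbb T;\mathbb C^2)$ consist of the disc algebra maps vanishing at $0$. If $g\in A_0$ and $g(\mathbb T)\subset K$, then $g(\mathbb D)\subset K$ by convexity. So (2.1) gives
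$$\operatorname{Re}x(g'(0))\le\max_{\mathbb T}p(g)\qquad(g\in A_0).$$
By the Hahn–Banach theorem, the left side extends to a real-linear functional on $C(\mathbb T;\mathbb C^2)$ with the same bound. Write the extension as $\operatorname{Re}\int g\cdot d\sigma$, where $\sigma$ is an $X$-valued measure and the dot is the bilinear pairing.

Testing on $A_0$ gives $\int\lambda\,d\sigma=x$ and $\int\lambda^nd\sigma=0$ for $n\ge2$. By the F. and M. Riesz theorem, $d\sigma=\bar\lambda h\,dm$, where $m$ is normalized arc length, $h\in H^1(\mathbb D;X)$ and $h(0)=x$. Hence
$$\operatorname{Re}\int_{\mathbb T}\bar\lambda\,h\cdot g\,dm\le1$$
for all continuous $g:\mathbb T\to K$. By Poisson approximation and dominated convergence, the same holds for all measurable $g:\mathbb T\to K$.

Equality holds for the boundary values of $\varphi$ and $\psi$. Replace $\varphi$ on an arbitrary measurable set by a point from a countable dense subset of $K$. It follows that for almost every $\lambda\in\mathbb T$,
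$$\operatorname{Re}\big[\bar\lambda\,h(\lambda)\cdot(\varphi(\lambda)-z)\big]\ge0\quad\text{for all }z\in K.\tag{4.5}$$
The same holds for $\psi$.

Put $\delta=\varphi-\psi$. By (4.5) for both maps, the $H^1$ function $h\cdot\delta/\lambda$ has zero real part on $\mathbb T$. It vanishes at $0$, so $h\cdot\delta\equiv0$.

For real $t$, the $H^1$ function
$$h(\lambda)\cdot\big(\varphi(\lambda)-\varphi(e^{it}\lambda)\big)/\lambda$$
has nonnegative real part on $\mathbb T$, by (4.5), and hence on $\mathbb D$. It vanishes for $t=0$. Differentiating at $t=0$, for fixed $\lambda\in\mathbb D$, shows that $h\cdot\varphi'$ is real-valued. Being holomorphic, it is the constant $x(\varphi'(0))=1$. Likewise $h\cdot\psi'\equiv1$.

So $h(\lambda)$ is a nonzero form on $\mathbb C^2$ that annihilates both $\delta(\lambda)$ and $\delta'(\lambda)$. The Wronskian $\det(\delta,\delta')$ therefore vanishes identically, and $\delta$ is a scalar function times a fixed vector $v\ne0$. Since $\delta\not\equiv0$, we get $h\cdot v\equiv0$. The annihilator of $v$ is one-dimensional, so $h=ax$ for a scalar function $a\in H^1$ with $a(0)=1$.

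Let $R:\mathbb D\to x(\Omega)$ be the Riemann map with $R(0)=0$ and $R'(0)>0$. Its boundary values lie in $x(K)$. By (4.5), the $H^1$ function $a\,(x\circ\varphi-R)/\lambda$ has nonnegative real part. Evaluating at $0$ gives $R'(0)\le1$.

By (F2), $\varphi(\mathbb D)\subset\Omega$. Thus $R^{-1}\circ x\circ\varphi$ is a self-map of $\mathbb D$ that fixes $0$ and has derivative $1/R'(0)\ge1$ there. By the Schwarz lemma it is the identity. ∎

### Step 3. One linear form serves every point

For a nonzero $\ell\in X$, call a holomorphic map $\varphi:\mathbb D\to\Omega$ an *$\ell$-disc* if $\ell\circ\varphi$ is a conformal map onto $\ell(\Omega)$.

Let $r(\ell,w)$ be the conformal radius of $\ell(\Omega)$ at $\ell(w)$. It is continuous in $\ell$. Indeed, with $w=0$, we have $(1-\varepsilon)\ell(\Omega)\subset\ell'(\Omega)\subset(1+\varepsilon)\ell(\Omega)$ for $\ell'$ near $\ell$. By the Schwarz lemma, a holomorphic map $\varphi:\mathbb D\to\Omega$ with $\varphi(0)=w$ is an $\ell$-disc if and only if
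$$|\ell(\varphi'(0))|=r(\ell,w).\tag{4.6}$$

**Lemma 6.** *Assume (2). Then any two points of $\Omega$ lie on an $\ell$-disc for some $\ell$.*

*Proof.* We first show that
$$\gamma_K(w;v)=\max_{\ell\ne0}\frac{|\ell(v)|}{r(\ell,w)}.\tag{4.7}$$
The maximum exists by continuity and homogeneity. It is at most $\gamma_K(w;v)$, by (F1) applied to $\ell$ followed by a Riemann map.

For the reverse inequality, suppose $\gamma_K(w;v)=1$. Given $t>0$, choose $y\in X$ with $y(v)=\|y\|_w=t$. Apply Lemma 2 to $(X,\|\cdot\|_w)$ and $y$. The resulting vectors $y_j$ span $X$, and
$$\sum_jc_j=2+\|y\|_2^2\le2+t^2,\qquad\sum_jc_j|y_j(v)|^2\ge|y(v)|^2=t^2.$$
So some $y_j$ satisfies $|y_j(v)|^2\ge t^2/(2+t^2)$, and some other $y_i$ is linearly independent of it. Lemmas 4 and 5 give $r(y_j,w)=1$. Letting $t\to\infty$ proves (4.7).

Given two points, take a disc $\varphi$ through them as in (F3). By (4.7), it satisfies (4.6) for some $\ell$. ∎

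**Lemma 7.** *Assume (2). There is a single $\ell_0\ne0$ such that every point of $\Omega$ lies on an $\ell_0$-disc.*

*Proof.* Convex functions are differentiable almost everywhere, so some $p\in\partial K$ has a unique real supporting hyperplane. Write it as $\operatorname{Re}\ell_0(z-p)=0$.

Fix $q\in\Omega$, and take $q_n\in\Omega$ with $q_n\to p$. By Lemma 6 there are $\ell_n$-discs $\varphi_n$ with $\varphi_n(0)=q$ and $\varphi_n(\lambda_n)=q_n$. Normalize the $\ell_n$ to have Euclidean norm one. Passing to a subsequence, we may assume that $\ell_n\to\ell$ and $\varphi_n\to\varphi$ locally uniformly. By (F2), $\varphi(\mathbb D)\subset\Omega$. By (4.6) and the continuity of $r$, the map $\varphi$ is an $\ell$-disc.

Suppose that $\ell(p)\in\ell(\Omega)$, say $\ell(p)=\ell(\varphi(\lambda_*))$ with $\lambda_*\in\mathbb D$. The univalent function $\ell_n\circ\varphi_n-\ell_n(q_n)$ has $\lambda_n$ as its only zero. Hurwitz's theorem gives $\lambda_n\to\lambda_*$. Then $p=\varphi(\lambda_*)\in\Omega$, which is false.

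Thus $\ell(p)$ is a boundary point of the convex domain $\ell(\Omega)$. Some unimodular multiple of $\ell$ therefore defines a supporting hyperplane of $K$ at $p$. By uniqueness, $\ell$ is a multiple of $\ell_0$. So $\varphi$ is an $\ell_0$-disc through $q$. ∎

### Step 4. The body is a product

Translate so that $0\in\Omega$; this does not affect (3). Choose linear coordinates $(\zeta,\eta)$ with $\ell_0=\zeta$. Put
$$D=\ell_0(\Omega),\qquad K_\zeta=\{\eta:(\zeta,\eta)\in K\}.$$
By Lemma 7, every point of $\Omega$ lies on the graph of a holomorphic function on $D$, with the whole graph contained in $K$. By Montel's theorem, the same is true of every point of $K$ lying over $D$. By (F2), such a graph through a point of $\partial K$ is the graph of a complex affine function.

Consider the support function of the fibres,
$$H(\zeta,\theta)=\max_{\eta\in K_\zeta}\operatorname{Re}(e^{-i\theta}\eta).$$
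It is concave in $\zeta\in D$, because $K$ is convex. For each $\theta$, choose $b(\theta)\in K_0$ attaining $H(0,\theta)$. Then $(0,b(\theta))\in\partial K$, so there is $a(\theta)\in\mathbb C$ with $a(\theta)\zeta+b(\theta)\in K_\zeta$ for all $\zeta\in D$.

The function $H(\zeta,\theta)-\operatorname{Re}\big[e^{-i\theta}(a(\theta)\zeta+b(\theta))\big]$ is concave and nonnegative on $D$. It vanishes at the interior point $0$, so it vanishes identically:
$$H(\zeta,\theta)=\operatorname{Re}\big[e^{-i\theta}(a(\theta)\zeta+b(\theta))\big].\tag{4.8}$$

We show that $a$ is constant. Choose $s>0$ with $s\overline{\mathbb D}\subset D$. Since $a(\theta')\zeta+b(\theta')\in K_\zeta$ for $|\zeta|\le s$, equation (4.8) gives
$$s\,|a(\theta)-a(\theta')|\le\operatorname{Re}\big[e^{-i\theta}(b(\theta)-b(\theta'))\big].$$
Interchange $\theta$ and $\theta'$ and add:
$$2s\,|a(\theta)-a(\theta')|\le\operatorname{Re}\big[(e^{-i\theta}-e^{-i\theta'})(b(\theta)-b(\theta'))\big].$$
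Divide any interval into $n$ equal parts, with division points $\theta_0,\dots,\theta_n$. Put $\Delta_k=e^{-i\theta_k}-e^{-i\theta_{k-1}}$. Then
$$2s\,|a(\theta_n)-a(\theta_0)|\le\operatorname{Re}\sum_{k=1}^n\Delta_k\big(b(\theta_k)-b(\theta_{k-1})\big).$$
Here $b$ is bounded, $\Delta_k=O(1/n)$, and $\Delta_{k+1}-\Delta_k=O(1/n^2)$. Summation by parts shows that the right side is $O(1/n)$. Hence $a$ is constant.

By (4.8), $K_\zeta=K_0+a\zeta$ for all $\zeta\in D$. Since $K=\overline\Omega$, the linear map $(\zeta,\eta)\mapsto(\zeta,\eta-a\zeta)$ takes $K$ onto $\overline D\times K_0$. This proves Theorem B. ∎

The Corollary follows from Theorems A and B. For its last statement, note that if a product of planar convex bodies is a norm ball, then both factors are discs centred at $0$.

## 5. Proof of Theorem C

In a two-dimensional Hilbert space with orthonormal basis $b_1,b_2$, take the six unit vectors
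$$b_1,\quad b_2,\quad (b_1\pm b_2)/\sqrt2,\quad(b_1\pm ib_2)/\sqrt2,$$
with weights $c_j=1/3$. They satisfy $\sum c_jy_jy_j^*=I$. If all six numbers $|\langle y_j,v\rangle|$ are equal, then $|v_1|=|v_2|$ and $v_1\bar v_2=0$, so $v=0$. The constant $\beta_0$ of this system in Proposition 3 is therefore less than $\sqrt2$.

With $n=2$ and $k=1$, that proposition gives a $3\times3$ counterexample as soon as
$$\|\cdot\|_2\le\|\cdot\|_w\le M\|\cdot\|_2,\qquad M<\sqrt2/\beta_0,$$
for some interior point $w$ and some inner product. By duality, it suffices to find points $w$ at which $\gamma_K(w;\cdot)$ is within a factor arbitrarily close to $1$ of a Hilbert norm. We use the classical scaling method of Graham and Pinchuk (see [11]), applied to both $K$ and its convex hull.

Let $K=\overline\Omega$, where $\Omega$ is bounded with $C^2$ boundary. Choose a point of $K$ farthest from the origin, and move it to $0$ by a translation. After a unitary change of coordinates,
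$$K\subset\{\operatorname{Re}z_1\ge c|z|^2\}\quad\text{for some }c>0,$$
and near $0$ the domain is given by $\operatorname{Re}z_1>\rho(\operatorname{Im}z_1,z_2)$. Here $\rho$ is $C^2$, with $\rho(0)=0$ and $d\rho(0)=0$. The quadratic Taylor polynomial $Q$ of $\rho$ is positive definite on $\mathbb R\times\mathbb C$. Let $B$ be its real bilinear form, and write
$$Q(0,z_2)=\alpha|z_2|^2+\operatorname{Re}(bz_2^2),\qquad\alpha>0.$$

The convex domain $S=\{\operatorname{Re}z_1>Q(0,z_2)\}$ is biholomorphic to the ball, via $z_1\mapsto z_1-bz_2^2$ and a Cayley transform. Its Kobayashi norm at $o=(1,0)$,
$$\kappa(v)=\inf\{\tau>0:\ \tau\varphi'(0)=v\text{ for some holomorphic }\varphi:\mathbb D\to S,\ \varphi(0)=o\},$$
is therefore a Hilbert norm. Put $A_t(z)=(z_1/t^2,z_2/t)$. We claim that
$$\gamma_{A_tK}(o;v)\to\kappa(v)\qquad(t\downarrow0).\tag{5.1}$$

*Upper bound.* Every compact subset of $S$ lies in $A_t\Omega$ for small $t$. Applying (2.1) to relatively compact discs in $S$ gives $\limsup\gamma_{A_tK}(o;v)\le\kappa(v)$.

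*Lower bound.* Let $C_t=A_t(\operatorname{conv}K)$. We first show that any limit of points of $C_t$, as $t\to0$, lies in $\overline S$. Fix $\varepsilon\in(0,1)$ and $\eta\in\mathbb C$. In a fixed neighbourhood of $0$, points of $K$ satisfy $\operatorname{Re}z_1\ge(1-\varepsilon)Q(\operatorname{Im}z_1,z_2)$. By the convexity of $Q$, they also satisfy
$$\operatorname{Re}z_1\ge(1-\varepsilon)\big[2tB\big((\operatorname{Im}z_1,z_2),(0,\eta)\big)-t^2Q(0,\eta)\big].$$
Outside that neighbourhood, $\operatorname{Re}z_1$ is bounded below on $K$ by a positive constant, while the right side is $O(t)$. So for small $t$ this affine inequality holds on $K$, and hence on $\operatorname{conv}K$. Rescaling, we find that a limit point $\zeta$ satisfies
$$\operatorname{Re}\zeta_1\ge(1-\varepsilon)\big[2B\big((0,\zeta_2),(0,\eta)\big)-Q(0,\eta)\big].$$
Taking $\eta=\zeta_2$ and letting $\varepsilon\to0$ gives $\zeta\in\overline S$.

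Fix $v\neq0$. By (F3) there are discs $\varphi_t:\mathbb D\to C_t$ with $\varphi_t(0)=o$ and $\gamma_{C_t}(o;v)\,\varphi_t'(0)=v$. They are locally uniformly bounded, because $C_t\subset\{\operatorname{Re}z_1\ge c|z_2|^2\}$. Every limit disc lies in $\overline S$ and passes through $o$, so it lies in $S$ by the maximum principle. Hence $\liminf\gamma_{C_t}(o;v)\ge\kappa(v)$. Since $A_tK\subset C_t$, we have $\gamma_{A_tK}\ge\gamma_{C_t}$. This proves (5.1).

Pointwise convergence of norms on $\mathbb C^2$ is uniform on the unit sphere. Also, $A_t$ is an isometry from $\gamma_K((t^2,0);\cdot)$ to $\gamma_{A_tK}(o;\cdot)$. So $w=(t^2,0)$ has the required property for small $t$. ∎

## References

1. J. Agler, *Rational dilation on an annulus*, Ann. of Math. 121 (1985).
2. J. Agler and N. J. Young, *A commutant lifting theorem for a domain in $\mathbb C^2$ and spectral interpolation*, J. Funct. Anal. 161 (1999).
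3. T. Andô, *On a pair of commutative contractions*, Acta Sci. Math. (Szeged) 24 (1963).
4. W. Arveson, *Subalgebras of $C^*$-algebras II*, Acta Math. 128 (1972).
5. J. A. Ball and H. Sau, *Rational dilation of tetrablock contractions revisited*, arXiv:1907.10832.
6. T. Bhattacharyya, S. Pal and S. Shyam Roy, *Dilations of $\Gamma$-contractions by solving operator equations*, Adv. Math. 230 (2012).
7. R. G. Douglas, P. S. Muhly and C. Pearcy, *Lifting commuting operators*, Michigan Math. J. 15 (1968).
8. M. A. Dritschel and S. McCullough, *The failure of rational dilation on a triply connected domain*, J. Amer. Math. Soc. 18 (2005).
9. A. Gupta, S. Mandal, A. Pal and B. Paul, *Operator theory on domains arising from $\mu$-synthesis: functional models and rational dilation*, arXiv:2612.00107.
10. R. Gupta, A. Mal, G. Misra and S. K. Ray, *A two-dimensional subspace of $\ell_\infty^3$ has a unique operator space structure if and only if it is isometric to $\ell_\infty^2$*, arXiv:2610.26738.
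11. M. Jarnicki and P. Pflug, *Invariant Distances and Metrics in Complex Analysis*, 2nd ed., de Gruyter, 2013.
12. F. John, *Extremum problems with inequalities as subsidiary conditions*, Courant Anniversary Volume, 1948.
13. S. Mandal and S. K. Ray, *Failure of rational dilation on the tetrablock via Parrott homomorphisms*, arXiv:2609.37698.
14. R. Meyer, *Adjoining a unit to an operator algebra*, J. Operator Theory 46 (2001).
15. G. Misra, A. Pal and C. Varughese, *Contractivity and complete contractivity for finite dimensional Banach spaces*, arXiv:1604.01872.
16. S. Pal, *From Stinespring dilation to Sz.-Nagy dilation on the symmetrized bidisc and operator models*, New York J. Math. 20 (2014).
17. S. Pal, *Rational dilation on the symmetrized tridisc: failure, success and unknown*, arXiv:1610.00425.
18. S. Pal and N. Tomar, *On rational dilation on two domains associated with the $\mu$-synthesis*, arXiv:2612.14194.
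19. S. Parrott, *Unitary dilations for commuting contractions*, Pacific J. Math. 34 (1970).
20. V. I. Paulsen, *Representations of function algebras, abstract operator spaces, and Banach space geometry*, J. Funct. Anal. 109 (1992).
21. G. Pisier, *Introduction to Operator Space Theory*, Cambridge University Press, 2003.
22. S. K. Ray, *Unique operator space structures on a family of two dimensional Banach spaces*, arXiv:2610.04608.
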